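\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\def\proof{{\sc Proof. }}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Ac{\mathcal{A}}
\def\Box{\square}
\def\<{\langle}
\def\>{\rangle}
\def\rk{{\rm rk}}

\title{Billiards and Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small {\bf Abstract.} Let a particle be reflected by a connected
smooth hypersurface in a Euclidean, spherical or hyperbolic space of
dimension $n\ge 3$. Assume that this billiard is completely
integrable, with integrals that are polynomial, or merely meromorphic,
in the momenta. We show that the hypersurface lies in a quadric,
provided that its second fundamental form has rank at least 2
somewhere. In particular, a compact hypersurface of $\R^n$ with such
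integrals is an ellipsoid. This settles the polynomial Birkhoff
conjecture in all dimensions greater than 2. We also prove that a
compact hypersurface with a complete system of real analytic integrals
is convex.}

\section{Introduction}

A {\em wall} will be a $C^\infty$ hypersurface in a Riemannian
manifold. In the {\em billiard} with a given wall, a particle moves
along geodesics and is reflected elastically when it meets the wall. A
function of the position and the momentum is an {\em integral} if
neither the motion nor the reflections change it. A billiard in
dimension $n$ is {\em Liouville integrable} if it has $n$ independent
Poisson commuting integrals.

The billiard in an ellipsoid is Liouville integrable, and its integrals
are polynomials in the momenta. This goes back to Jacobi and Chasles,
see \cite{KT}, and see \cite{Ves} for spherical and hyperbolic spaces.
The Birkhoff conjecture asks whether ellipsoids are the only closed
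convex walls with integrable billiards. In its {\em polynomial}, or
algebraic, version the integrals are required to be polynomial in the
momenta. We deal with this version. For the planar problem without any
restriction on the form of the integrals, see e.g. \cite{KS,BM3}.

In dimension 2, the polynomial conjecture is a theorem. S. Bolotin
\cite{Bol1,Bol2} showed that the wall must be algebraic, and proved
that it is a conic under a nonsingularity assumption on its
complexification. M. Bialy and A. Mironov \cite{BM1,BM2}, developing a
method of S. Tabachnikov \cite{Tab}, located the singular points and
the inflection points of the dual complex curve. A. Glutsyuk
\cite{Gl1} completed the proof on all surfaces of constant curvature.

Much less is known in higher dimensions. M. Berger \cite{Ber} and P.
Gruber \cite{Gr} proved that only quadrics have caustics, and Glutsyuk
\cite{Gl2} carried Berger's theorem over to spaces of constant
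curvature. However, the definition of integrability does not provide a
hypersurface all of whose tangent lines are reflected to tangent lines.
Nor can one hope for a literal extension of the planar theorem, which
uses one integral besides the energy, since any hypersurface of
revolution has such an integral. As far as we know, the polynomial
conjecture has been open for every $n\ge 3$.

We prove it in a local form (Theorem \ref{main}). Let $S$ be a
connected wall in a Euclidean, spherical or hyperbolic space of
dimension $n\ge 3$, whose second fundamental form has rank at least 2
at one point. If the billiard has a complete system of integrals that
are meromorphic in the momenta, then $S$ is an open subset of a
quadric. The wall need not be closed, convex or analytic. The integrals
need not commute, as long as they form a complete system in the sense
of Mishchenko and Fomenko. The conclusion even survives the addition of
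an arbitrary analytic potential and magnetic field. For compact walls
in $\R^n$, the assumption on the rank holds automatically.

The idea of the proof comes from V. Timorin's paper \cite{Tim} on maps
that take lines to circles. Timorin extends a real geometric condition
to complex vectors and tests it on the cone $(x,x)=0$, which is
invisible over the reals. The outcome is that certain Taylor
coefficients of the map are divisible by $(x,x)$ \cite[Lemma 4.2]{Tim}.
This divisibility is strong enough to produce an algebraic model, in
his case a Hopf map of a Clifford algebra. We follow the same route
with the second fundamental form in place of $(x,x)$. A strictly convex
wall has no real asymptotic directions, but for $n\ge 3$ it has complex
ones at every real point. Testing integrability on these directions, we
find that the cubic term of the wall is divisible by the quadratic
term. This property characterizes quadrics.

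The test rests on the fact that integrals degenerate near a line having
contact of order exactly 3 with the wall. That inflections obstruct
polynomial integrals is familiar from the planar theory \cite{Tab,BM1},
and Lemma \ref{even} below is a local form of this phenomenon. Normal
forms near such lines were studied by R. Melrose \cite{Mel} and V.
Arnold \cite{Arn}. The new step is to show that independent integrals
remain independent on the family of all these lines, which is
impossible for a complete system.

Where the wall is saddle-shaped, the asymptotic directions are real,
and no assumption on the dependence on complex momenta is needed. Thus
we also show that the billiard in a compact non-convex hypersurface of
$\R^n$ never has a complete system of real analytic integrals (Theorem
\ref{convex}). We make no claim about convex walls with arbitrary real
analytic integrals, or about non-compact walls whose second fundamental
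form has rank at most 1 everywhere.

Section 2 contains the definitions, and Section 3 recalls a
characterization of quadrics. In Section 4, we state the main theorems
and a micro-local theorem behind them. Section 5 compares the wall with
a cubic parabola, and Section 6 uses this to prove the micro-local
theorem. The main theorems are deduced in Section 7. Section 8 treats
Kepler billiards and magnetic billiards.

\section{Billiards and their integrals}

Let $M$ be a real analytic Riemannian manifold of dimension $n$. We
consider Hamiltonians on $T^*M$ of the form
\begin{equation}
\label{ham}
H(x,p)=\tfrac12|p-\alpha(x)|^2+V(x),
\end{equation}
where $\alpha$ is an analytic 1-form and $V$ is an analytic function.
The velocity $v$ is the vector dual to $p-\alpha(x)$. The case
$\alpha=0$, $V=0$ is called the {\em free motion}. Denote by $D$ the
differentiation along the Hamiltonian vector field of $H$.

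Let a wall $S$ be given locally by an equation $f(x)=0$, where $f$ is
smooth and $df\ne 0$. Set
$$
f_1=Df,\qquad f_2=D^2f,\qquad f_3=D^3f.
$$
The function $f_j$ is a polynomial of degree at most $j$ in $p$, and
$f_1=df(v)$. The reflection in $S$ is the map
\begin{equation}
\label{refl}
\sigma(x,p)=\left(x,\ p-\frac{2f_1(x,p)}{|df|^2}\,df\right).
\end{equation}
This formula makes sense for all $x$ near $S$ and for complex $p$. It
defines an involution, which preserves $H$ and changes the sign of
$f_1$.

Choose analytic coordinates near a point of $S$, and let
$O\subset\C^n$ be a connected complex neighborhood of this point. A
meromorphic function $F$ on $O\times\C^n$ is called a {\em meromorphic
integral} if $DF=0$ and
\begin{equation}
\label{inv}
F(\sigma\eta)=F(\eta)\quad
\mbox{whenever $F$ is holomorphic at $\eta$ and at $\sigma\eta$,}
\end{equation}
for all real covectors $\eta$ based on $S$. This class includes all
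integrals that are polynomial or rational in $p$ with analytic
coefficients.

{\bf Remark.} For the free motion in a space of constant curvature, the
analyticity of the coefficients of a polynomial integral is automatic.
Indeed, on a connected open set, any polynomial in $p$ with smooth
coefficients that is constant along geodesics is a polynomial in the
momenta of Killing vector fields \cite{Th}. So it is enough for a
polynomial integral to be given on one side of the wall.

Integrals $F_1,\dots,F_N$ form a {\em complete system} if
\begin{equation}
\label{compl}
dF_1\wedge\dots\wedge dF_N\not\equiv 0,\qquad
\rk\bigl(\{F_i,F_j\}\bigr)\le 2(N-n).
\end{equation}
For $N=n$ this is Liouville integrability. For $N>n$ it covers the
non-commutative integrability of \cite{MF}. We say that a billiard is
{\em meromorphically integrable} if a complete system of meromorphic
integrals exists near every point of the wall.

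{\bf Example 1.} Consider the free motion in the ellipsoid
$\sum x_i^2/\lambda_i=1$, where all $\lambda_i$ are different. A
complete system is formed by the commuting integrals
$$
p_i^2+\sum_{j\ne i}\frac{(x_ip_j-x_jp_i)^2}{\lambda_i-\lambda_j},
\qquad i=1,\dots,n.
$$

{\bf Example 2.} Let a wall in $\R^n$ be invariant under all rotations
about the $x_n$-axis. The energy and the functions
$$
\sum_{i<j\le m}(x_ip_j-x_jp_i)^2,\qquad m=2,\dots,n-1,
$$
are $n-1$ independent commuting polynomial integrals. Hence $n-1$
commuting integrals are not enough to make a wall a quadric.

\section{Quadrics}

Spheres and hyperbolic spaces are covered by standard affine charts, in
which geodesics are straight lines. These are the central projections
and the Klein model. A {\em quadric} is a hypersurface given by an
equation of degree 2 in these charts. The second fundamental form of a
hypersurface agrees, up to a nonzero factor, with the one computed in
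an affine chart.

Let a hypersurface be the graph $t=u(x)$ of a smooth function. Put
$$
h(v)=d^2u(v,v),\qquad c(v)=d^3u(v,v,v),
$$
and write $h(v,w)$ for the polarization of $h$. If $\rk\,h\ge 2$, then
$h$ has no repeated factors over $\C$. In this case, a polynomial is
divisible by $h$ if and only if it vanishes on the complex cone $h=0$.

\begin{prop}
\label{MPB}
Suppose that at every point $\rk\,h\ge 2$ and $c$ is divisible by $h$.
Then near each of its points the graph coincides with an irreducible
quadric that is nonsingular at this point.
\end{prop}

This is the classical theorem of Maschke, Pick and Berwald, see
\cite{NP}. We include a proof, since we allow $h$ to be degenerate.

\proof
Write $c=3\ell h$, where $\ell$ is a smooth 1-form. In coordinates,
\begin{equation}
\label{u3}
u_{ijk}=\ell_iu_{jk}+\ell_ju_{ik}+\ell_ku_{ij}.
\end{equation}
Set $m(v,w)=(\partial_w\ell)(v)-\ell(v)\ell(w)$. Differentiating the
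relation $c=3\ell h$ along $w$ and using (\ref{u3}), we get
$$
d^4u(v,v,v,w)=3m(v,w)h(v)+6\ell(v)\ell(w)h(v)+6\ell(v)^2h(v,w).
$$
This says that, at a fixed point $x$, the quartic form
$$
P(v)=\tfrac14d^4u(v,v,v,v)-3\ell(v)^2h(v)
$$
has derivative $3m(v,w)h(v)$ in the direction $w$. Thus all partial
derivatives of $P$ are divisible by $h$, and so is $P$ by the Euler
formula. Since $h$ has no repeated factors, $P$ is divisible by $h^2$.
Write $P=\frac34\mu h^2$, where $\mu$ is a smooth function of $x$. Then
$m(v,w)=\mu h(v,w)$, that is,
\begin{equation}
\label{l1}
\partial_j\ell_i=\ell_i\ell_j+\mu u_{ij}.
\end{equation}
The symmetry of $\partial_k\partial_j\ell_i$ in $j$ and $k$ now gives
$$
(\partial_k\mu-\mu\ell_k)u_{ij}=(\partial_j\mu-\mu\ell_j)u_{ik}.
$$
The Hessian has two independent rows, hence
\begin{equation}
\label{m1}
d\mu=\mu\ell.
\end{equation}
By (\ref{u3})--(\ref{m1}), the quantities $u,u_i,u_{ij},\ell_i,\mu$
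satisfy a closed system of ordinary differential equations along every
segment. So their values at one point determine $u$ near this point.

After an affine change of coordinates, we may assume that this point is
$0$ and that $u(0)=0$, $du(0)=0$. Let $h_0,\ell_0,\mu_0$ be the values
of $h,\ell,\mu$ at $0$. The quadric
$$
t=\tfrac12h_0(x)+\ell_0(x)t+\tfrac12\mu_0t^2
$$
is irreducible, because its homogeneous equation has rank
$\rk\,h_0+2\ge 4$. Near the origin it is the graph of a function
$$
\tilde u=\tfrac12h_0+\tfrac12\ell_0h_0+
\tfrac12\ell_0^2h_0+\tfrac18\mu_0h_0^2+\dots
$$
This function satisfies our hypothesis, since a complex line meeting a
quadric with multiplicity at least 3 is contained in it. The expansion
shows that $\tilde u$ has the same initial data $h_0,\ell_0,\mu_0$ as
$u$. Therefore, $u=\tilde u$ near $0$.
$\Box$

\begin{lemma}
\label{cont}
Let $S$ be a connected wall in a Euclidean, spherical or hyperbolic
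space. Let $U$ be either the set of points where the second fundamental
form has rank at least 2, or the set of points where it is indefinite.
Suppose that $U$ is nonempty and satisfies the hypothesis of
Proposition \ref{MPB} in affine charts. Then $U=S$, and $S$ is an open
subset of the nonsingular part of a quadric.
\end{lemma}

\proof
The set $U$ is open. Two irreducible quadrics with a common piece of a
hypersurface coincide. Hence a connected component $U_0$ of $U$ is an
open subset of the nonsingular part of a single quadric $Q$. Let
$\rho\ge 4$ be the rank of its homogeneous equation. It suffices to
show that any point $x\in S$ in the closure of $U_0$ belongs to $U$.

Suppose that $Q$ is singular at $x$. In an affine chart centered at
$x$, it is then given by a quadratic form $g$ of rank $\rho$. Equip the
chart with a Euclidean metric. The second fundamental form of $Q$ at a
nonsingular point is the restriction of $d^2g/|dg|$ to the tangent
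hyperplane. The restrictions of $d^2g$ to hyperplanes are all nonzero,
so their norms are bounded below, whereas $dg$ vanishes at $x$. Thus
the second fundamental form of $U_0$ is unbounded near $x$. This
contradicts the smoothness of $S$.

Therefore, $Q$ is nonsingular at $x$, and by continuity $S$ and $Q$
have the same 2-jet there. The second fundamental form of $Q$ has
constant rank $\rho-2$ at nonsingular points, hence locally constant
signature. It follows that $x\in U$.
$\Box$

\section{Main theorems}

\begin{thm}
\label{main}
Let $M$ be an open subset of the Euclidean, spherical or hyperbolic
space of dimension $n\ge 3$, with any Hamiltonian of the form
(\ref{ham}). Let $S\subset M$ be a connected wall such that the
billiard is meromorphically integrable.
\begin{enumerate}
\item If the second fundamental form of $S$ has rank at least 2 at
some point, then $S$ is an open subset of a quadric.
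\item If $M\subset\R^n$ and $S$ is compact, then $S$ is an ellipsoid.
\end{enumerate}
\end{thm}

The polynomial Birkhoff conjecture is the special case of part 2 in
which the motion is free and the complete system consists of $n$
commuting polynomials.

\begin{thm}
\label{convex}
Consider the free motion in $\R^n$, $n\ge 3$, with a compact connected
wall $S$. Suppose that there is a complete system of integrals that are
real analytic on a connected open subset of $T^*\R^n$ containing all
nonzero covectors based on $S$. Then $S$ bounds a convex body.
\end{thm}

Both theorems follow from a statement about germs, which holds on any
analytic Riemannian manifold. A {\em complex covector} is a pair
$\xi=(x,p)$, where $x$ is a real point and $p\in T_x^*M\otimes\C$. Call
it {\em asymptotic} if
$$
f(\xi)=f_1(\xi)=f_2(\xi)=0,
$$
and the differentials of $f_1$ and $f_2$ with respect to $p$ are
linearly independent at $\xi$. Denote the set of asymptotic covectors
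by $\Ac$. For the free motion, a covector is asymptotic if its velocity
is a nonsingular point of the complex null cone of the second
fundamental form. Note that $\sigma$ fixes every point of $\Ac$.

A {\em germ of an integral} at $\xi\in\Ac$ is a germ at $\xi$ of a
meromorphic function $F$ of $2n$ complex variables such that $DF=0$ and
(\ref{inv}) holds for all complex covectors $\eta$ near $\xi$ that are
based on $S$. Complete systems of germs are defined by (\ref{compl}).

\begin{lemma}
\label{cx}
A complete system of meromorphic integrals on $O\times\C^n$ gives a
complete system of germs at every asymptotic covector based in $O$. The
integrals from Theorem \ref{convex} give a complete system of germs at
every real asymptotic covector.
\end{lemma}

\proof
Fix $x\in S\cap O$. If the fiber $\{x\}\times\C^n$ lies in the polar
set of $F$, then (\ref{inv}) says nothing about this fiber. Otherwise
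$F$ and $F\circ\sigma$ restrict to meromorphic functions on the fiber.
They agree on a dense open subset of $\R^n$, hence everywhere. The
conditions (\ref{compl}) pass to all germs by the identity theorem.

A real asymptotic covector of the free motion is nonzero. Real analytic
integrals extend holomorphically to a complex neighborhood of it, and
the same argument applies in this neighborhood.
$\Box$

\begin{thm}
\label{micro}
If there is a complete system of germs of integrals at an asymptotic
covector $\xi$, then $f_3(\xi)=0$.
\end{thm}

\section{Connection with the cubic parabola}

Throughout this section, $\xi=(x_0,p_0)$ is an asymptotic covector with
$f_3(\xi)\ne 0$.

The wall is not assumed to be analytic, so we use formal series. Let
$R$ be the ring of complex formal power series in $x-x_0$ and $p-p_0$.
A smooth function of a complex covector that is holomorphic in $p$ has
a Taylor series in $R$. We denote the series by the same letter as the
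function. Taking Taylor series commutes with $D$ and with the pull-back
$\sigma^*$. The differential of such a function is regarded as a
complex linear combination of the $2n$ forms $dx_i,dp_i$.

We can include $f$ in a smooth coordinate system on $M$, and $f_1,f_2$
in a holomorphic coordinate system on the fibers near $\xi$. Denote the
remaining $2n-3$ coordinates by $s$; of these, $n-1$ are real and $n-2$
are complex. They parameterize $\Ac$ near $\xi$. Put
$$
\bar R=R/(f),\qquad I=(f,f_1,f_2)\subset R.
$$
A function that vanishes at all complex covectors near $\xi$ based on
$S$ has zero image in $\bar R$. The image of a function in $R/I$ is the
Taylor series, in the variables $s$, of its restriction to $\Ac$.

The Hamiltonian vector field of $H$ is holomorphic near $\xi$. It does
not vanish at $\xi$, since $Df_2(\xi)\ne 0$. Choose holomorphic
coordinates $y,w_1,\dots,w_{2n-1}$ centered at $\xi$ in which
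$D=\partial/\partial y$. The kernel of $D$ in $R$ is
$$
R_0=\C[[w]].
$$
The series $f$ has order exactly 3 on the $y$-axis. By the formal
Weierstrass preparation theorem, it is a unit times a monic cubic
polynomial in $y$ over $R_0$. Adding to $y$ an element of the maximal
ideal of $R_0$, we remove the quadratic term and keep the formula
$D=\partial/\partial y$. Thus
\begin{equation}
\label{prep}
f=\varepsilon\cdot(y^3+ay+b),
\end{equation}
where $\varepsilon$ is a unit of $R$, and $a,b$ belong to the maximal
ideal of $R_0$.

Differentiating (\ref{prep}) twice, we see that $I=(y,a,b)$. The
differentials of $f,f_1,f_2$ are independent at $\xi$, hence so are
those of $y,a,b$. Therefore, there are elements
$z=(z_1,\dots,z_{2n-3})$ of $R_0$ such that
$$
R_0=\C[[a,b,z]],\qquad R_0\cap I=aR_0+bR_0.
$$
By the Weierstrass division theorem, $\bar R$ is a free $R_0$-module
with basis $1,y,y^2$. In particular, $R_0$ is a subring of $\bar R$.
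Put $q=3y^2+a$. Then $\bar R=\C[[y,q,z]]$, and in this ring
\begin{equation}
\label{ab}
a=q-3y^2,\qquad b=2y^3-qy,\qquad f_1=\varepsilon q.
\end{equation}
One may think of $(a,b)$ as a line in the plane of a cubic parabola.
Then $y$ is a point where the line meets the parabola, and $q$ is the
difference of the slopes at this point.

Give $y$ weight 1, $q$ weight 2, and all $z_i$ weight 0. Then $a$ and
$b$ have weights 2 and 3. The {\em initial part} of a nonzero element
of $\bar R$ is the sum of its terms of the lowest weight. It is a
polynomial in $y$ and $q$ with coefficients in $\C[[z]]$. Since
$\sigma^*f=f$, the reflection acts on $\bar R$.

\begin{lemma}
\label{init}
If $G\in\bar R$ has initial part $G_0(y,q)$, then $\sigma^*G$ has
initial part $G_0(y,-q)$.
\end{lemma}

\proof
By (\ref{refl}), the automorphism $\sigma^*$ is the identity modulo
$f_1$. So by (\ref{ab}) we have $\sigma^*g\equiv g$ modulo $q$ for
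every $g\in\bar R$. This applies to $y$, to $\varepsilon$, and to all
series in $z$. The relation $\sigma^*(\varepsilon q)=-\varepsilon q$
then gives $\sigma^*q\equiv -q$ modulo $q^2$. The weight of $q$ exceeds
the weights of $y$ and $z$. Hence $\sigma^*$ sends $g(z)y^iq^j$ to
$g(z)y^i(-q)^j$ plus terms of higher weight.
$\Box$

\begin{lemma}
\label{even}
Let $P(a,b)$ be a non-constant polynomial over a field of
characteristic 0, homogeneous with respect to the weights 2 and 3. Then
the polynomial $P(q-3,\,2-q)$ is neither even nor odd in $q$. In
particular, it is nonzero.
\end{lemma}

\proof
Over the algebraic closure, $P$ is a constant times a nonempty product
of factors of the form $a$, $b$ and $b^2+\lambda a^3$. Our substitution
turns these factors into
$$
-3\left(1-\tfrac13q\right),\qquad 2\left(1-\tfrac12q\right),\qquad
(4-27\lambda)(1-q)+(1-9\lambda)q^2+\lambda q^3.
$$
For $\lambda=4/27$, the last expression equals
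$-\frac13q^2(1-\frac49q)$. Thus each factor is a nonzero multiple of
$q^j(1-\gamma q+\dots)$, where $\gamma$ is one of the numbers
$\frac13,\frac12,1,\frac49$. The product has the same form, with
$\gamma$ replaced by a sum of such numbers. This sum is a positive
rational number, so two consecutive powers of $q$ occur in the product.
$\Box$

\begin{prop}
\label{key}
Let $G\in R_0\cap I$. If $\sigma^*G$ is divisible by $G$ in $\bar R$,
then $G=0$.
\end{prop}

\proof
Suppose that $G\ne 0$. Expand $G$ in powers of $a$ and $b$, and let
$P(a,b)$ be the part of the lowest weight. Its coefficients lie in
$\C[[z]]$, and its weight is positive because $G\in I$. By Lemma
\ref{even}, the polynomial
$$
G_0(y,q)=P(q-3y^2,\ 2y^3-qy)
$$
is nonzero. Hence it is the initial part of $G$ in $\bar R$.

Let $\sigma^*G=eG$. By Lemma \ref{init}, the initial part $e_0$ of $e$
has weight 0, and $G_0(y,-q)=e_0(z)G_0(y,q)$. Applying this twice, we
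get $e_0^2=1$, so $e_0=\pm1$. Now put $y=1$. We obtain a contradiction
with Lemma \ref{even} over the field of fractions of $\C[[z]]$.
$\Box$

\section{Integrals on the set of asymptotic covectors}

We apply Proposition \ref{key} first to the denominator of an integral,
and then to a relation between integrals. In both propositions below,
$\xi\in\Ac$ and $f_3(\xi)\ne 0$. Note that $f_3$ does not vanish at
points of $\Ac$ close to $\xi$, and that germs of integrals at $\xi$
define germs of integrals at these points. Each of the conditions
(\ref{compl}) is inherited by the new germs. So we are free to move
$\xi$ slightly within $\Ac$.

\begin{prop}
\label{pole}
A germ $F$ of an integral at $\xi$ is holomorphic at some points of
$\Ac$ arbitrarily close to $\xi$.
\end{prop}

\proof
Use the holomorphic coordinates $(y,w)$ chosen before (\ref{prep}).
Expand $F$ as a Laurent series in $y$, whose coefficients are
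meromorphic germs in $w$. Since $\partial F/\partial y=0$, only the
constant term is present. Hence $F=A/B$, where $A$ and $B$ belong to
the ring $\C\{w\}$ of convergent series. This ring is factorial, and we
take $A$ and $B$ coprime.

At all complex covectors near $\xi$ based on $S$, we have
\begin{equation}
\label{AB}
A\cdot\sigma^*B=B\cdot\sigma^*A.
\end{equation}
Indeed, if $B$ vanishes identically on a fiber, then both sides vanish
on it. On any other fiber, $B\cdot\sigma^*B$ is nonzero on a dense
subset, and there (\ref{AB}) follows from (\ref{inv}). Thus (\ref{AB})
holds in $\bar R$.

By coprimality, the multiplication by $A$ is injective on
$\C\{w\}/(B)$. The ring $\bar R$ is flat over $\C\{w\}$, being a free
module over its completion $R_0$. Therefore, the multiplication by $A$
is injective on $\bar R/(B)$. Now (\ref{AB}) shows that $B$ divides
$\sigma^*B$ in $\bar R$. By Proposition \ref{key}, we have
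$B\notin I$. Hence $B$ does not vanish identically on any neighborhood
of $\xi$ in $\Ac$.
$\Box$

For $\eta\in\Ac$, denote by $T_\eta\subset\C^{2n}$ the common kernel of
$df$, $df_1$ and $df_2$ at $\eta$. It is spanned by the vectors
$\partial/\partial s_j$.

\begin{prop}
\label{indep}
Let $F_1,\dots,F_N$ be holomorphic germs of integrals at $\xi$ such
that $dF_1\wedge\dots\wedge dF_N\not\equiv 0$. Then there are points
$\eta\in\Ac$ arbitrarily close to $\xi$ at which the restrictions of
$dF_1,\dots,dF_N$ to $T_\eta$ are linearly independent.
\end{prop}

\proof
Let $r$ be the maximal rank of the matrix
$(\partial F_i/\partial s_j)$ on a small neighborhood of $\xi$ in
$\Ac$. Suppose that $r<N$. Move $\xi$ to a point where the rank equals
$r$. Renumbering the integrals and subtracting constants, we may assume
that the first $r$ rows are independent at $\xi$, and that
$F_i(\xi)=0$ for all $i$.

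Denote by $\hat F_i$ the image of $F_i$ in $R/I$. The series
$\hat F_1,\dots,\hat F_r$ can be included in a system of formal
coordinates of $R/I$. All minors of order $r+1$ of our matrix vanish on
$\Ac$ near $\xi$, so their Taylor series vanish. Hence $\hat F_N$ does
not depend on the remaining coordinates. In other words,
$\hat F_N=\phi(\hat F_1,\dots,\hat F_r)$ for some formal series $\phi$
(for $r=0$ this means $\hat F_N=0$).

Consider the element
$$
G=F_N-\phi(F_1,\dots,F_r)
$$
of $R$. It belongs to $I$ by construction. Since all $F_i$ are
integrals, $G$ belongs to $R_0$, and $\sigma^*G=G$ in $\bar R$. By
Proposition \ref{key}, we have $G=0$. But then the holomorphic form
$dF_1\wedge\dots\wedge dF_N$ has zero Taylor series, contrary to the
assumption.
$\Box$

{\sc Proof of Theorem \ref{micro}.}
Suppose that $f_3(\xi)\ne 0$, and let $F_1,\dots,F_N$ be a complete
system of germs. Apply Proposition \ref{pole} to each $F_i$ in turn,
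and then apply Proposition \ref{indep}. We find a point
$\eta=(x,p)\in\Ac$ at which all $F_i$ are holomorphic, and their
differentials are independent on $T_\eta$.

Let $W\subset\C^{2n}$ be the span of the Hamiltonian vectors of
$F_1,\dots,F_N$ at $\eta$, and $W^\perp$ its symplectic complement. We
have $\dim W=N$. By (\ref{compl}),
$$
\dim(W\cap W^\perp)=N-\rk\bigl(\{F_i,F_j\}(\eta)\bigr)\ge
2n-N=\dim W^\perp.
$$
Thus $W^\perp\subset W$.

The Hamiltonian vector $X_f$ of $f$ at $\eta$ is tangent to the line
$\tau\mapsto(x,\,p+\tau\,df)$. Since $f_1(\eta)=0$, the reflection acts
on this line by $\tau\mapsto-\tau$. Each $F_i$ is therefore an even
function of $\tau$, and $dF_i(X_f)=0$. This means that
$X_f\in W^\perp$, whence $X_f\in W$.

It follows that at $\eta$ the nonzero form $df$ is a linear combination
of $dF_1,\dots,dF_N$. But $df$ vanishes on $T_\eta$, where these forms
are independent. This is a contradiction.
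$\Box$

\section{Divisibility by the second fundamental form}

Fix $x\in S$. Using the velocity $v$ as a coordinate, identify the
complex hyperplane $f_1=0$ in the fiber over $x$ with
$T_xS\otimes\C$. In this section, $f_2$ and $f_3$ are regarded as
polynomials on this hyperplane. The asymptotic covectors over $x$ are
precisely the zeros of $f_2$ at which its differential is nonzero.

Let $K(v)$ be the part of degree 2 of $f_2$, and $C(v)$ the part of
degree 3 of $f_3$. In the variables $(x,v)$, the potential and the
magnetic field contribute to $D$ only terms that do not raise the
degree in $v$. Hence $K(v)$ and $C(v)$ are the second and the third
derivatives of $f$ along the geodesic with initial velocity $v$. In
particular, $K$ is a nonzero multiple of the second fundamental form.

The next lemma plays the part of \cite[Lemma 4.2]{Tim}. It holds on any
analytic Riemannian manifold.

\begin{lemma}
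\label{div}
Suppose that the billiard is meromorphically integrable and that
$\rk\,K\ge 2$ at $x$. Then $f_3$ is divisible by $f_2$, and $C$ is
divisible by $K$.
\end{lemma}

\proof
Since $\rk\,K\ge 2$, the polynomial $f_2$ has no repeated factors.
Therefore, the asymptotic covectors are dense in its complex zero set.
By Lemma \ref{cx} and Theorem \ref{micro}, the polynomial $f_3$
vanishes on this set. So $f_3$ is the product of $f_2$ and a polynomial
of degree at most 1. It remains to compare the terms of degree 3.
$\Box$

{\sc Proof of Theorem \ref{main}.}
In an affine chart, write $S$ as a graph $t=u(x)$, and take
$f=u(x)-t$. Geodesics are straight lines in this chart, so the
acceleration of a geodesic with velocity $v$ has the form $\psi(v)v$,
where $\psi$ is a 1-form. For $v$ tangent to $S$, the chain rule gives
$$
K=h,\qquad C=c+3\psi h,
$$
in the notation of Section 3. By Lemma \ref{div}, the form $c$ is
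divisible by $h$ wherever $\rk\,h\ge 2$. Part 1 now follows from Lemma
\ref{cont}.

Let $S\subset\R^n$ be compact. At a point of $S$ farthest from the
origin, the second fundamental form is definite, so its rank is
$n-1\ge 2$. By part 1, the wall is an open subset of a quadric. Being
compact and connected, it is a component of this quadric. The only
quadrics in $\R^n$ with a compact hypersurface as a component are
ellipsoids.
$\Box$

{\sc Proof of Theorem \ref{convex}.}
Let $U$ be the set of points of $S$ where $K$ is indefinite. By Lemma
\ref{cx} and Theorem \ref{micro}, at a point of $U$ the form $C=f_3$
vanishes at all real nonsingular points of the cone $K=0$. These points
are Zariski dense in the complex cone. Indeed, for $\rk\,K=2$ the cone
is a pair of real hyperplanes, and for $\rk\,K\ge 3$ it is irreducible
and has a real nonsingular point. Hence $C$ is divisible by $K$ on $U$.

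If $U$ were nonempty, then Lemma \ref{cont} would give $U=S$. This is
impossible, since $K$ is definite at some point. Thus the second
fundamental form is semi-definite everywhere, and all sectional
curvatures of $S$ are nonnegative. By Sacksteder's theorem \cite{Sac},
a compact connected smooth hypersurface of $\R^n$, $n\ge 3$, with
nonnegative sectional curvatures bounds a convex body.
$\Box$

\section{Kepler billiards and magnetic billiards}

So far we have used only the leading terms in Lemma \ref{div}. The
lower terms tie the quadric to the forces. We give two examples in
$\R^n$, $n\ge 3$. Recall that our integrals are defined at all energies
at once.

Quadrics of revolution with a focus at the center of attraction are
known to give integrable Kepler billiards \cite{TZ}. Here is a
converse.

\begin{prop}
Let $\alpha=0$ and $V=-\gamma/|x|$, where $\gamma\ne 0$. Let
$S\subset\R^n-0$ be a connected wall whose second fundamental form has
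rank at least 2 at some point. If the billiard is meromorphically
integrable, then $S$ lies either in a quadratic cone with vertex $0$,
or in a quadric of revolution with focus $0$, i.e. in a hypersurface
$|x|=L(x)$ with $L$ affine.
\end{prop}

\proof
By the proof of Theorem \ref{main}, the rank is at least 2 everywhere,
and we can take
$$
f=\tfrac12\<Qx,x\>+\<\beta,x\>+\tfrac12\delta,
$$
where $Q$ is a symmetric operator. Put $g=Qx+\beta$. Then
$$
f_2=\<Qv,v\>-\<g,\nabla V\>,\qquad
f_3=-3\<Qv,\nabla V\>-d^2V(g,v).
$$
On a tangent hyperplane, $f_2$ has degree 2, and $f_3$ has degree at
most 1. By Lemma \ref{div}, we have $f_3=0$ for all $v$ orthogonal to
$g$. For our potential, this reads
$$
|x|^2\<Qx,v\>=\<g,x\>\<x,v\>.
$$
Put $L_0(x)=\<\beta,x\>+\delta$. For $x\in S$ and $v\in T_xS$, we have
$\<Qx,v\>=-dL_0(v)$ and $\<g,x\>=-L_0(x)$. So the last equation says
that $L_0(x)/|x|$ is constant on $S$. If the constant is nonzero, then
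we get the second case. If it is zero, then $L_0$ vanishes identically,
since $S$ does not lie in a hyperplane. Then $f$ is homogeneous, and we
get the first case.
$\Box$

\begin{prop}
Consider the motion $\dot v=\Omega v$ in a uniform magnetic field,
where $\Omega\ne 0$ is a skew-symmetric operator. Suppose that the
billiard with a compact connected wall is meromorphically integrable.
Then $\Omega$ is a multiple of an orthogonal complex structure, and the
wall is a translate of an ellipsoid $\<Qx,x\>=1$ with
$Q\Omega=\Omega Q$. In particular, there are no such billiards in odd
dimensions.
\end{prop}

\proof
By Theorem \ref{main}, the wall is an ellipsoid. Place the origin at
its center, and take $f=\frac12(\<Qx,x\>-1)$. Then
$$
f_2=\<Qv,v\>+\<Qx,\Omega v\>,\qquad
f_3=3\<Qv,\Omega v\>+\<Qx,\Omega^2v\>.
$$
By Lemma \ref{div}, on each tangent hyperplane $f_3$ is a constant
multiple of $f_2$. Thus the ratio $\<Qv,\Omega v\>/\<Qv,v\>$ is
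constant on every vector hyperplane. As $n\ge 3$, it is constant on
$\R^n-0$. It vanishes at the eigenvectors of $Q$, hence identically.
This means that $Q\Omega=\Omega Q$, and that $f_3=0$ on all tangent
hyperplanes. So $\Omega^2$ preserves every vector hyperplane, and is
therefore a scalar. This scalar is negative, since $\Omega$ is
skew-symmetric and nonzero.
$\Box$

Keywords: billiard, quadric, polynomial integral, Birkhoff conjecture,
asymptotic direction.

\end{document}
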